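# From hyperbolic trapping to logarithmic decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that uniform hyperbolicity of the trapped set does not imply a polynomial resolvent bound. In each dimension at least eight we construct a smooth magnetic Schrödinger operator on a compact manifold, with an absorbing potential, whose trapped set is locally maximal and uniformly hyperbolic and whose resolvent is at least $\exp(h^{-c})$ along a sequence. On the associated circle bundle this gives a damped wave equation whose undamped set is uniformly hyperbolic modulo the circle action, but whose energy decays only like a power of $1/\log t$. A second metric, with an orbit equivalent trapped set, has polynomial decay. The mechanism is a quantum revival, which makes a hyperbolic homoclinic loop act on wave packets like an elliptic orbit.

## 1. Introduction

Let $(X,g)$ be a compact connected Riemannian manifold without boundary, let $\Delta_g\ge0$ be its Laplacian, and let $a\in C^\infty(X)$ be non-negative and not identically zero. The resolvent of
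$$P(h)=h^2\Delta_g+iha$$
near the energy $1$ governs the decay of solutions of the damped wave equation
$$(\partial_t^2+\Delta_g+a\partial_t)u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).$$
With $E(u,t)=\frac12\int_X|\partial_tu|^2+|\nabla u|^2$, the decay rate for data with $s>0$ extra derivatives is
$$f_s(t)=\sup\{E(u,t):\ \|(u_0,u_1)\|_{H^{1+s}\times H^s}\le1\}.$$
The *undamped set* $\mathcal N\subset S^*X$ is the union of the geodesics along which $a$ vanishes identically. If it is empty, the energy decays exponentially [RT]. Without any assumption on $\mathcal N$, Lebeau and Burq [Le, Bu] proved that
$$f_s(t)\le C_s(\log t)^{-2s},\qquad t\ge2. \tag{1.1}$$
The standard examples of logarithmic decay come from stable closed geodesics. We show that it also occurs for uniformly hyperbolic trapping.

### 1.1. Motivation

Christianson, Schenck, Vasy and Wunsch [CSVW] proved that a bound
$$\|(h^2\Delta_g+ia-z)^{-1}\|\le\alpha(h)/h,\qquad \alpha(h)=O(h^{-K}), \tag{1.2}$$
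for real $z$ near $1$ passes to $P(h)$, provided the projection of $\mathcal N$ avoids $\operatorname{supp}a$. They noted that $\alpha$ is polynomial in all known cases of unstable trapping, and they asked how far the trapped set alone determines the type of decay.

For hyperbolic trapping, the known results point to a uniform answer. One has $\alpha(h)=O(|\log h|)$ under a pressure condition [NZ1] and for normally hyperbolic symplectic trapped sets [WZ, NZ2]; for damped waves see also [Sc, Ri]. The pressure condition was removed in dimension two by the fractal uncertainty principle [BD, DJN, Va], which now has a higher-dimensional version [Co]. Zworski conjectured that hyperbolic trapping always produces a resonance-free strip [Zw1, Conjecture 3].

Hyperbolic sets can carry eigenfunctions when they are coisotropic submanifolds. This happens for some quantized toral automorphisms [Ke], and for the functions constant on the fibres of the Sol manifolds of [BT]. The latter occupy the whole base, however, so every nonzero damping acts on them. We do not know of an earlier example in which a hyperbolic set lying over the zero set of $a$ causes superpolynomial growth.

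### 1.2. Results

Suppose that a circle acts freely on $X$, preserving $g$ and $a$. Let $\partial_\theta$ be the generator and $p$ the associated momentum. The geodesic flow descends to each set $(S^*X\cap\{p=p_0\})/S^1$. Put
$$\mathcal N_{p_0}=(\mathcal N\cap\{p=p_0\})/S^1 .$$
We call $\mathcal N$ *uniformly hyperbolic modulo the circle action* if each nonempty $\mathcal N_{p_0}$ is a hyperbolic set of the reduced flow, with constants independent of $p_0$.

A function has *weight* $k$ if $\partial_\theta u=iku$. For $h=1/k$, the restriction of $h^2\Delta_g$ to such functions is a magnetic Schrödinger operator $h^2\nabla^*\nabla+U_0+h^2U_1$ on the $k$th power of a Hermitian line bundle over $X/S^1$. Its trapped set at energy $1$, for the absorbing potential $a$, is $\mathcal N_1$.

**Theorem 1.1.** *For every $d\ge9$ there are a compact connected $d$-manifold $X$ with a free circle action, a smooth invariant metric $g$, and a smooth invariant damping $a\ge0$, $a\not\equiv0$, with the following properties.*

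1. *$\mathcal N$ is uniformly hyperbolic modulo the circle action.*
2. *$\mathcal N_1$ is locally maximal and its projection avoids $\operatorname{supp}a$. The flow on it is orbit equivalent to the suspension of a hyperbolic automorphism of $\mathbb T^6$.*
3. *There are $c,C>0$ and integers $k_j<k_{j+1}\le Ck_j$ such that, for $h=1/k_j$, some function $u_h$ of weight $k_j$ and some real $z_h=1+O(h)$ satisfy*
$$\|u_h\|=1,\qquad au_h=0,\qquad \|(h^2\Delta_g-z_h)u_h\|\le\exp(-h^{-c}).$$

In particular, the resolvents of $P(h)$ and $h^2\Delta_g+ia$ at $z_h$ have norm at least $\exp(h^{-c})$, already on functions of weight $1/h$. So the analogue of (1.2) fails, for every $K$, for a magnetic Schrödinger operator whose trapped set is hyperbolic in the usual sense.

**Theorem 1.2.** *For this metric and damping, and every $s>0$,*
$$c_s(\log t)^{-Cs}\le f_s(t)\le C_s(\log t)^{-2s},\qquad t\ge2.$$
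*There is a second invariant metric $g_0$ on $X$ which satisfies parts 1 and 2 of Theorem 1.1, with the same damping and the same toral automorphism, but for which $f_1(t)\le C/t$.*

**Remark 1.3.** The proof needs the circle bundle to be nontrivial, and on $S^*X$ itself the symmetry contributes neutral directions. We do not settle the case of a scalar Laplacian whose undamped set is hyperbolic without reduction, and in particular the case of negative curvature. We also work with an absorbing potential rather than with Euclidean ends. The dimension and the exponent $c$ are not optimized.

The idea is as follows. A magnetic trapped set can contain closed symplectic tori, on which the return map is a hyperbolic automorphism. For special values of $h$, the quantized automorphism has a period of order $|\log h|$ [HB, BDB, FND]. Running it for slightly less than a period therefore *contracts* a wave packet in the unstable direction. Meanwhile the other degrees of freedom expand slowly. Once per round, a homoclinic excursion permutes the degrees of freedom, so that each is recompressed in turn. The excursion keeps unstable directions transverse to stable ones, and the classical flow remains hyperbolic.

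The other ingredients adapt known devices: Mañé's embedding of a flow as an invariant graph [Ma], magnetic flows on Sol manifolds [BP], perturbations of the linearized flow in the style of Franks and Bochi [Fr, Bo], and Gaussian beams [Ra].

## 2. Quantized tori and linear Hamiltonian flows

### 2.1. Revivals

Let $e^\mu=3+2\sqrt2$ and $A=\operatorname{diag}(e^\mu,e^{-\mu})$. Let $\mathbb L$ be the image of $\mathbb Z^2$ under a rotation conjugating $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ to $A$. Let $\mathbb L'$ be its image under $(x,y)\mapsto(-x,y)$. Neither lattice has a nonzero vector on a coordinate axis. Set
$$\Gamma=\mathbb L\times\mathbb L\times\mathbb L',\qquad \mathbf A=A^{99}\oplus A^{99}\oplus A .$$

Write $q=(q_1,q_2,q_3)\in(\mathbb R^2)^3$, and let $\sigma$ be the sum of the three area forms. The group $\Gamma$ acts freely on $\mathbb R^6\times(\mathbb R/2\pi\mathbb Z)$ by
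$$(q,\theta)\mapsto(q+\gamma,\ \theta-2\pi\sigma(\gamma,q)).$$
The quotient $\mathcal X$ is a circle bundle over $\mathbb R^6/\Gamma$, and $(q,\theta)\mapsto(\mathbf Aq,\theta)$ descends to it.

Let $\xi,p$ be dual to $q,\theta$. Define $G,\zeta\in\mathbb R^6$ by requiring, for all $v\in\mathbb R^6$,
$$\xi\cdot v-2\pi p\,\sigma(v,q)=-4\pi\sigma(v,G),\qquad \xi\cdot v+2\pi p\,\sigma(v,q)=4\pi\sigma(v,\zeta).$$
Then $G+\zeta=pq$, the vector $\zeta$ is $\Gamma$-invariant, and $\mathbf A$ acts by $(G,\zeta)\mapsto(\mathbf AG,\mathbf A\zeta)$. The components of $G$ Poisson commute with those of $\zeta$. Thus for $p=1$ the space $T^*\mathbb R^6$ is the symplectic direct sum of the six planes $G_i,\zeta_i$.

On functions of weight $k$ we use Weyl quantization with $h=1/k$, denoted by a hat. A metaplectic operator identifies $L^2(\mathbb R^6)$ with a tensor product of six copies of $L^2(\mathbb R)$, one for each plane. The operators
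$$W_vu(q)=e^{-2\pi ik\sigma(v,q)}u(q+v),\qquad W_vW_{v'}=e^{2\pi ik\sigma(v,v')}W_{v+v'},$$
are the Weyl translations of the $G$ factors. The periodization $\Pi=\sum_{\gamma\in\Gamma}W_\gamma$ takes Schwartz functions to functions of weight $k$ on $\mathcal X$, and
$$\|\Pi u\|^2=\langle\Pi u,u\rangle_{L^2(\mathbb R^6)}\le C\|\langle q\rangle^4u\|^2_{L^2(\mathbb R^6)}. \tag{2.1}$$

For a large integer $T$, define integers $l,k$ and parameters $h,\Omega$ by
$$(3+2\sqrt2)^{50T}=l+2k\sqrt2,\qquad h=1/k,\qquad\Omega=e^{\mu T}\asymp h^{-1/50}. \tag{2.2}$$
The next lemma is the short period phenomenon of [BDB, FND].

**Lemma 2.1.** *Let $F$ lie in the group generated by the translations in $\Gamma$ and by $A^{100T}$ acting on $G_1$ or on $G_2$. Let $\widehat F$ be a unitary quantization of $F$ on the $G$ factors. Then $\Pi\widehat F=e^{i\phi}\Pi$ for some $\phi\in\mathbb R$.*

*Proof.* This is clear for translations. Let $F=A^{100T}$ act on one of the two planes. The matrix $J_0=(A-3)/2$ preserves $\mathbb L$ and satisfies $J_0^2=2$. Since $l^2-8k^2=1$,
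$$F=(l+2kJ_0)^2=I+4k(4k+lJ_0).$$
In the corresponding tensor factor, the tempered distributions invariant under all $W_\gamma$, $\gamma\in\mathbb L$, form a space of dimension $2k$. This space is irreducible under the $W_v$ with $v\in\mathbb L/2k$ (see [HB, FND]). It is preserved by $\widehat F$, because $\widehat FW_v\widehat F^{-1}=W_{Fv}$.

For $v\in\mathbb L/2k$ we have $Fv-v\in2\mathbb L$, so $W_{Fv}=W_v$ on this space. By Schur's lemma $\widehat F$ is scalar there. As $\widehat F$ commutes with $\Pi$, the operator $\Pi\widehat F$ is a multiple of $\Pi$. The equality in (2.1) shows that the multiple has modulus one. ∎

### 2.2. Linear flows

Let $m=d-8$ and $n=m+3$. Introduce variables $r\in\mathbb R^m$ with duals $\rho$, and put
$$w=(\zeta,pr,\rho).$$
For $p=1$, the $w$-space is the sum of the $n$ symplectic planes $\zeta_i$ and $(r_i,\rho_i)$. Number them $1,\dots,n$, with $\zeta_2$ as plane $1$. Call $G_2$ plane $0$. On each plane choose linear symplectic coordinates $(x,y)$. On the three $G$ planes make the same choice, with $A$ expanding $x$ and contracting $y$. We let $\mathbf A$ act trivially on $(r,\rho)$.

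Put $\vartheta=(\sqrt2-1)\pi<\pi/2$. For $0\le s\le1$ define three symplectic maps.

- $D$ sends plane $i$ to plane $i+1$, cyclically in $1,\dots,n$, by the matrix $\operatorname{diag}(e^{\mu/n},e^{-\mu/n})$.
- $S_s$ first rotates plane $0$ by the angle $s\vartheta$. It then acts on planes $0$ and $1$ by
$$(b_0,b_1)\mapsto(b_0\cos\tfrac{\pi s}2-b_1\sin\tfrac{\pi s}2,\ b_0\sin\tfrac{\pi s}2+b_1\cos\tfrac{\pi s}2).$$
- $S'_s$ acts on the planes $G_1,G_3$ by
$$(v_1,v_3)\mapsto(v_1\cos\tfrac{\pi s}2+v_3\sin\tfrac{\pi s}2,\ -v_1\sin\tfrac{\pi s}2+v_3\cos\tfrac{\pi s}2).$$

A family of quadratic forms $Q_t$ *generates* the Hamilton flow of $\frac12Q_t$. "Gevrey" means $|\partial^jf|\le C^{j+1}j!^2$ locally. This class contains cutoff functions.

**Lemma 2.2.** *Given $C_0$, there are a Gevrey family of positive definite forms $Q_t(w)$ with $Q_{t+1}=Q_t\circ\mathbf A$, and quadratic forms $V_s(t,\cdot)$ on $\mathbb R^2$, with the following properties.*

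*(a) The flow $\Phi_t$ generated by $Q_t$ satisfies $\Phi_{1/3}=I$ and $\mathbf A\Phi_1=D$.*

*(b) For $t\in[0,\frac13]$, $Q_t$ is a sum of forms on the $n$ planes. For $t\in[\frac12,\frac34]$, $Q_t\ge C_0|w|^2$.*

*(c) $V_s$ is smooth in $s$, Gevrey in $t$, and supported in a fixed compact subset of $\{0<t<\frac13\}$. Moreover $V_0=0$, and the flow generated by $Q_t(w)+V_s(t,G_2+\zeta_2)$ equals $S_s$ at time $\frac13$.*

*Proof.* Let $R_\phi$ be the $2\pi$-periodic flow generated by $|x|^2+|y|^2$. If $Q_t$ generates $\Phi_t$, then $R_{\phi(t)}\Phi_t$ is generated by
$$\phi'(t)(|x|^2+|y|^2)+Q_t\circ R_{-\phi(t)}. \tag{2.3}$$
Inserting full turns therefore makes a generator as positive as we please.

Consider the linear forms $\ell(G_2+M\zeta_2)$, with $\ell\in(\mathbb R^2)^*$ and $M\in SL_2(\mathbb R)$. They are dense in $(\mathbb R^4)^*$. Hence finitely many squares $\ell_i(G_2+M_i\zeta_2)^2$ form a basis of the quadratic forms on $\mathbb R^4$.

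Choose a $1$-periodic Gevrey path $M(t)$ with $M(0)=I$ and $M(t_i)=M_i$ at distinct rationals $t_i\in(0,1)$. After multiplying it by $R_{2\pi Lt}$, with $L$ a large common denominator, we may assume that its generator $Q^\flat_t(\zeta_2)$ is positive. Add potentials $\sum_ic_i\phi_i(t)\ell_i(G_2+\zeta_2)^2$, where $\phi_i$ is a narrow Gevrey bump at $t_i$ with integral one. The derivatives of the time-one map in the $c_i$, at $c=0$, correspond to the forms
$$\int\phi_i(t)\,\ell_i(G_2+M(t)\zeta_2)^2\,dt .$$
These still form a basis. So every element of $Sp(4,\mathbb R)$ near $I$ is such a time-one map, with coefficients $c_i$ depending smoothly on it.

Choose $J$ so large that all the maps $S_{si/J}S_{s(i-1)/J}^{-1}$, $1\le i\le J$, lie in this neighbourhood of $I$. Near $[0,\frac13]$ use the form $3JQ^\flat_{3Jt}$ on plane $1$. On the other planes use constant positive forms whose flows have period $\frac13$. Realizing the $i$th of these maps on the $i$th of $J$ equal subintervals gives (c).

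The equivariance of $Q_t$ and the condition $\Phi_1=\mathbf A^{-1}D$ prescribe $\Phi_t$ near $t=1$. Join the two prescribed pieces by any Gevrey path in the connected group $Sp(2n,\mathbb R)$, and apply (2.3) between them. ∎

Let $\mathbf D=\mathbf A\oplus D$ act on the variables $(G,w)$. Let $B=|x|^2-|y|^2$, summed over all $n+3$ planes.

**Lemma 2.3.** *There are $T_0\in\mathbb N$ and $\eta>0$ such that $B(Mv)-B(v)\ge\eta|v|^2$ whenever $M$ is within $\eta$ of $\mathbf D$, or of some $\mathbf D^{T_0+1}S'_{s'}S_s\mathbf D^{T_0}$ with $s,s'\in[0,1]$.*

*Proof.* The map $\mathbf D$ expands $x$ and contracts $y$ by a factor at least $e^{\mu/n}$. Since $\cos(s\vartheta)>0$, the $xx$ block of $S'_{s'}S_s$ is uniformly invertible. Hence, if $(x',y')=\mathbf D^{T_0+1}S'_{s'}S_s\mathbf D^{T_0}(x,y)$, then
$$|x|+|y'|\le Ce^{-\mu T_0/n}(|x'|+|y|).$$
For large $T_0$, the form $|x'|^2+|y|^2-|x|^2-|y'|^2$ is therefore positive definite. The rest follows by compactness. ∎

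## 3. The metrics and their undamped sets

### 3.1. Construction

Let
$$X=(\mathbb R_t\times\mathcal X\times\mathbb T^m_r)\big/\,(t+1,q,\theta,r)\sim(t,\mathbf Aq,\theta,r).$$
This manifold has dimension $d$, and the circle acts by translation in $\theta$. In Sections 3 and 4, $t$ denotes this coordinate. Formulas are written for $0\le t\le1$, and one passage through this interval is called a *period*.

Fix a nonzero $(c_1,c_2)\in\mathbb L$ and put
$$q^\sharp=((0,c_2),\,0,\,(c_1,0)).$$
Modulo $\mathbb L'$ we have $q^\sharp_3\equiv(0,c_2)$, so $q_3^\sharp$ is homoclinic to $0$ under $A$. The compact set
$$\mathcal O=\{0\}\cup\{A^jq_3^\sharp:j\ne0\}\subset\mathbb R^2/\mathbb L'$$
does not contain $q^\sharp_3$. Choose an open disc $\mathcal U$ about $q_3^\sharp$ whose closure is disjoint from $\mathcal O$ and from $A^j\overline{\mathcal U}$ for $1\le j\le2T_0$. Let $\psi\in C_c^\infty(\mathcal U;[0,1])$ equal $1$ near $q_3^\sharp$.

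We use the logarithmic cutoffs $\chi_\varepsilon(\varrho)=\chi(\log\varrho/\log\varepsilon)$, where $\chi:\mathbb R\to[0,1]$ is smooth, equals $0$ on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. Thus $\chi_\varepsilon=1$ for $\varrho\le\varepsilon^2$, $\chi_\varepsilon=0$ for $\varrho\ge\varepsilon$, and
$$(\varrho\partial_\varrho)^j\chi_\varepsilon=O(1/|\log\varepsilon|),\qquad j\ge1. \tag{3.1}$$

Write $v=(q_1-q_1^\sharp,\,q_3-q_3^\sharp)$. Let $\mathcal I$ be the quadratic form whose Hamilton flow in the $G$ variables is $S'_s$. Take a Gevrey bump $\beta\ge0$ supported in $(\frac12,\frac34)$ with integral one, and set
$$K_t(q)=\beta(t)\chi_{\varepsilon_1}(|v|)\,\mathcal I(v).$$
For $\lambda\in[0,1]$ let $\kappa_\lambda$ be the time-one map of the Hamiltonian $\lambda K_t(G)$. The functions $\mathcal I$ and $|v|^2$ Poisson commute. So $\kappa_\lambda$ is $S'_{\lambda\chi_{\varepsilon_1}(|v|)}$ composed with the flow of $|v|^2$ for the time $\lambda\mathcal I\chi_{\varepsilon_1}'/(2|v|)$. By (3.1),
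$$d\kappa_\lambda=S'_{\lambda\chi_{\varepsilon_1}(|v|)}+O(1/|\log\varepsilon_1|).$$
Fix $\varepsilon_1$ so small that $K_t$ is supported in $\{q_3\in\mathcal U\}$, and that this error changes the products in Lemma 2.3 by less than $\eta/2$. Then fix $Q_t$ and $V_s$ as in Lemma 2.2, with $C_0>\sup\|K_t''\|$. Primes denote derivatives in $q$.

Let $\tau$ be dual to $t$. Define
$$E=\tau+\lambda(pK_t-K_t'\zeta),\qquad V=V_{\lambda\psi(q_3)\chi_\varepsilon(|q_2|)}(t,q_2),$$
and
$$H=E^2+(E-p)^2+Q_t(w)+\lambda K_t''(\zeta,\zeta)+Nr_1\big((E-p)^2+Q_t(\zeta,0,0)\big)+p^2V. \tag{3.2}$$
The constant $N$ is fixed in Lemma 3.1 below.

The functions $E,p,\zeta,\rho$ are linear coordinates on the cotangent fibres, and $V=O(\varepsilon^2)$. Hence $H$ is a positive definite quadratic form for $|r|\le r_0(N)$ and small $\varepsilon$. It is well defined on $X$, because $K_t$ and $V$ vanish near $t=0,1$.

Let $g_\lambda$ be a smooth family of invariant metrics on $X$ whose dual forms equal $H$ on $\{|r|\le r_0/2\}$, and put $g=g_1$. Let $a=a(r)\ge0$ be smooth, with zero set $\{|r|\le\delta\}$. The small constants $\delta$ and then $\varepsilon$ remain to be chosen. All statements in this section are uniform in $\lambda$.

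### 3.2. The flow without the potential

Let $H^\circ$ be (3.2) without its last term. Consider the level $H^\circ=p=1$ near
$$\Lambda=\{w=0,\ E=p=1\}.$$
There $E=1-\frac12(Q_t+\lambda K_t''(\zeta,\zeta))+O(|w|^3)$. Since $G=q-\zeta$, Taylor's formula gives
$$-\tau=-1+\lambda K_t(G)+\tfrac12Q_t(w)+O(|w|^3). \tag{3.3}$$
This is the Hamiltonian of the reduced flow when $t$ is used as time. Thus $\Lambda$ is invariant, and the return map on it is $\mathbf A\kappa_\lambda$. The full return map has derivative $\mathbf A\,d\kappa_\lambda\oplus D$ along $\Lambda$.

**Lemma 3.1.** *For $N$ large, every complete trajectory in $\{H^\circ=1,\ r=0\}$ lies in $\Lambda\cup(-\Lambda)$.*

*Proof.* On $\{r=0\}$, the function $H^\circ$ is independent of $N$, and so are all its first derivatives except $\partial_{r_1}H^\circ$. The equation $0=\dot r=\partial_\rho Q_t$ expresses $\rho$ as a $t$-dependent linear function of $\zeta$. Differentiating this relation shows that $\dot\rho=O(1)$, uniformly in $N$. On the other hand,
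$$\dot\rho_1=-N\big((E-p)^2+Q_t(\zeta,0,0)\big)-\partial_{r_1}Q_t . \tag{3.4}$$
So $(E-p)^2+|w|^2=O(1/N)$, and hence $E^2=1+O(1/N)$. It follows that $|\dot t|=|2E+2(E-p)|\ge1$ for large $N$.

The trajectory therefore passes through $\{0<t<\frac13\}$. There Lemma 2.2(b) gives $\rho=0$ and $\partial_{r_1}Q_t=0$. Now (3.4) gives $\zeta=0$ and $E=p=\pm1$. The sets $\pm\Lambda$ are invariant, so the lemma follows. ∎

Since $dV=O(\varepsilon)$, trajectories of $H$ converge to trajectories of $H^\circ$ on bounded time intervals as $\varepsilon\to0$. By Lemma 3.1 and compactness,
$$\sup_{\mathcal N}\operatorname{dist}(\cdot,\Lambda\cup(-\Lambda))\to0\qquad\text{as }\delta,\varepsilon\to0. \tag{3.5}$$

### 3.3. Hyperbolicity

**Lemma 3.2.** *If $\delta$ and then $\varepsilon$ are small enough, each $g_\lambda$ satisfies parts 1 and 2 of Theorem 1.1.*

*Proof.* By time reversal it suffices to work near $\Lambda$. Take a sequence $\delta,\varepsilon\to0$, and for each term take one period of an undamped geodesic. We claim that, along a subsequence, the derivative of the reduced return map converges to
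$$\mathbf D\,(d\kappa_\lambda\oplus I)\,S_s\qquad\text{for some }s\in[0,1]. \tag{3.6}$$
On $[\frac13,1]$ we have $V=0$, and (3.3) applies. So we must show that the interval $[0,\frac13]$ contributes $S_s$.

If the geodesics miss $\operatorname{supp}V$, this holds with $s=0$. Otherwise $q_2\to0$ uniformly on the interval, and $q_3$ tends to a constant. By (3.1), the Hessian of $V$ along the geodesic differs by $o(1)$ from the $q_2$-Hessian of $V_{s(t)}$, where
$$s(t)=\lambda\psi(q_3(t))\,\chi_\varepsilon(|q_2(t)|).$$
It is enough to show that $s(t)$ tends to a constant for almost every $t$. The coefficients of the variational equation then converge boundedly and in $L^1$, and Lemma 2.2(c) gives the claim.

By Lemma 2.2(b), Hamilton's equations give
$$|\dot q_2|\asymp|\zeta_2|,\qquad|\dot\zeta_2|\le C(|q_2|+|\zeta_2|).$$
If $(q_2,\zeta_2)\equiv0$, then $\chi_\varepsilon=1$ throughout. Otherwise, divide this pair by its initial size $\varrho$. A subsequence converges uniformly to a nowhere vanishing limit, and the first component converges in $C^1$. The zeros of the limiting first component are simple, hence finite in number. At every other time, $\log|q_2(t)|=\log\varrho+O(1)$. Therefore $\chi_\varepsilon(|q_2(t)|)-\chi_\varepsilon(\varrho)\to0$, which proves (3.6).

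Call a period *exceptional* if $q_3\in\mathcal U$ at its start. For the other periods the limit (3.6) is $\mathbf D$. By the choice of $\mathcal U$, exceptional periods are more than $2T_0$ apart when $\delta,\varepsilon$ are small. Group each of them with the $T_0$ periods on either side, and leave the remaining periods single. Lemma 2.3 applies to every block. This is the quadratic form version of the cone criterion [KH], with uniform constants, and part 1 follows.

For part 2, first consider $H^\circ$ and $p=1$. By (3.3), the return map acts on $w$ as $Dw+O(|w|^2)$, uniformly in $G$. Since $D$ is hyperbolic, an orbit on which $w$ stays small for all time has $w=0$. Hence, for small $\delta$, the only trajectories staying in $\{|r|\le\delta\}$ are those of $\Lambda$.

Fix such a $\delta$. For small $\varepsilon$, compactness then puts $\mathcal N_1$ inside $\{|r|<\delta/2\}$. This gives both the separation from $\operatorname{supp}a$ and local maximality.

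Finally, the sets $\mathcal N_1(g_\lambda)$ are hyperbolic and have a common isolating neighbourhood. By structural stability [KH] they are orbit equivalent to one another. For $\lambda=0$ the set is $\Lambda/S^1$, the suspension of $\mathbf A$. ∎

## 4. Proof of Theorem 1.1

It remains to construct the quasimodes. We take $\lambda=1$, let $T\to\infty$ with $T\equiv1\pmod n$, and define $k,h,\Omega$ by (2.2). Consecutive values of $k$ have bounded ratios.

We shall construct Schwartz functions $u_j(t)$ of $(q,r)\in\mathbb R^{6+m}$, for $0\le j<T$ and $0\le t\le1$. The function $u_j$ describes the beam in its $j$th period, and $u_{j+1}$ continues $u_j$ through the gluing map $\mathbf A$. Let $u_T$ be the continuation of $u_{T-1}$. We shall arrange that
$$\Pi u_T(t)=\Pi u_0(t)\qquad\text{for }t\text{ near }0. \tag{4.1}$$
Then
$$u=e^{ik\theta}\chi_0(r)\sum_{j=0}^{T-1}\Pi u_j \tag{4.2}$$
is a smooth function on $X$. Here $\chi_0\in C_c^\infty(\{|r|<\delta\})$ equals $1$ near $0$, so $au=0$.

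### 4.1. The model operators

The vector fields $Y_i$ with symbols $E,p,\zeta,\rho$ preserve the measure $dt\,dq\,d\theta\,dr$. Let $g^{ij}$ be the coefficients of $H$ in this frame, and put $\omega=\det(g^{ij})^{-1/4}$. Conjugation by the square root of the Riemannian density turns $h^2\Delta_g$ into the self-adjoint operator
$$\mathcal P=-h^2\sum Y_ig^{ij}Y_j+h^2U,\qquad U=\omega^{-1}\sum Y_i(g^{ij}Y_j\omega).$$

We use two models for $\mathcal P$.

- In period $0$ we replace $K_t$ by $\beta(t)\mathcal I(v)$ and $V$ by $V_1(t,q_2)$. This is exact in a fixed neighbourhood of $q^\sharp$.
- In the other periods we put $K_t=V=0$. This is exact for $q_3\notin\mathcal U$, whatever the values of $q_1$ and $q_2$.

In both models, $g^{ij}$ and $U$ depend only on $t,r$ and $q_2$. They depend on $q_2$ only in period $0$, at times in the support of $V_1$. Since $K_t$ is now a quadratic polynomial, we have exactly
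$$\widehat E=hD_t+K_t(\widehat G)-\tfrac12K_t''(\widehat\zeta,\widehat\zeta).$$

Look for the beam in the form
$$u_j(t)=e^{i(t+j)/h}\,\varphi_j(t)\otimes b_j(t).$$
Here $\varphi_j$ lives in the factors $G_1,G_3$ and solves $(hD_t+K_t(\widehat G))\varphi_j=0$. The function $b_j$ lives in the planes $0,\dots,n$. On this ansatz, $\widehat E$ acts on $b_j$ as $1+hD_t-\frac12K_t''(\widehat\zeta,\widehat\zeta)$.

Rescale the planes $0,\dots,n$ by $h^{1/2}$ and expand $U$ in its Taylor series. The two leading terms containing $K_t''$ cancel, and $h^{-1}(\mathcal P-1)$ acts on $b_j$ as
$$L_0+\sum_{i\ge1}h^{i/2}L_i,\qquad L_0=2D_t+\widehat{Q_t}+\widehat{V_1}. \tag{4.3}$$
The term $\widehat{V_1}$ occurs only in period $0$. Each $L_i$ is a polynomial in $\widehat w,\widehat q_2,D_t$, of order at most two in $D_t$. Its degree is at most $i+2$ when $D_t$ is given degree two.

### 4.2. The factors $G_1$ and $G_3$

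Over $T$ periods, $\varphi$ evolves by the quantization of $\mathbf A^T\kappa$, where
$$\kappa\big(q^\sharp+(v_1,v_3)\big)=q^\sharp+(v_3,-v_1).$$
We suppress the second component here. Let $\gamma=((-c_1,-c_2),(-c_1,c_2))\in\mathbb L\times\mathbb L'$. Since $A^{99T}=A^{100T}A^{-T}$, we can write
$$\mathbf A^T\kappa=F\Psi,\qquad\Psi(q)=(A^{-T}\oplus A^T)(\kappa(q)+\gamma),$$
with $F$ in the group of Lemma 2.1.

The point $q^*=((-c_1/\Omega,c_2),(c_1,c_2/\Omega))$ satisfies
$$\kappa(q^*)+\gamma=((-c_1,c_2/\Omega),(c_1/\Omega,c_2)),$$
so $\Psi(q^*)=q^*$. The linear part of $\Psi$ is $(v_1,v_3)\mapsto(A^{-T}v_3,-A^Tv_1)$. It is conjugate by $I\oplus A^T$ to the orthogonal map $S_1'$.

Let $\varphi_0(0)$ be the standard Gaussian state, squeezed by $I\oplus A^T$ and then translated to $q^*$. It is an eigenvector of $\widehat\Psi$. Hence $\varphi_T$ is a unimodular multiple of $\widehat F\varphi_0(0)$.

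In period $0$, the centre of the beam stays within $O(\Omega^{-1})$ of $q^\sharp$. In period $j$, for $1\le j<T$, its third component is $(c_1e^{\mu(j-T)},c_2e^{-\mu j})$ modulo $\mathbb L'$. This point is within $O(\Omega^{-1/2})$ of $\mathcal O$. Thus the centre always lies a fixed distance inside the region where the model is exact. The width in $G_3$ is $O(h^{1/2}\Omega)$ throughout, and the same holds for $G_1$ in period $0$.

### 4.3. The remaining factors

Let $\mathcal M_t$ be the metaplectic propagator of $L_0$, with $t$ now running through all $T$ periods and the gluing map applied at integer times. By Lemma 2.2, $\mathcal M_T$ quantizes $(A^{99T}\oplus D^T)S_1$.

Let $\Sigma$ act on plane $i$ by $\operatorname{diag}(\Omega^{s_i},\Omega^{-s_i})$, where
$$s_0=0,\qquad s_1=1,\qquad s_i=(i-1)/n\quad(2\le i\le n).$$
Put
$$R=\Sigma^{-1}(A^{-T}\oplus D^T)S_1\Sigma .$$
As $T\equiv1\pmod n$, all powers of $\Omega$ cancel. The map $R$ permutes the planes in the cycle
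$$0\to2\to3\to\dots\to n\to1\to0.$$
The first arrow is rotation by $\vartheta$, the last is $-I$, and the others are the identity. Hence $R$ is unitary and independent of $T$, and $R^{n+1}$ is rotation by $\sqrt2\,\pi$ on every plane.

Normalize $\widehat R$ so that it fixes the standard Gaussian $\mathbf g$. It preserves the span of the Hermite functions of each degree $\ell$. Its eigenvalues $\nu$ on that span satisfy $\nu^{n+1}=e^{\pm i\sqrt2\pi\ell}$. Since $\sqrt2$ is a quadratic irrational,
$$|1-\nu|\ge c/\ell,\qquad\ell\ge1. \tag{4.4}$$

Write $b_j(t)=\mathcal M_{t+j}\widehat\Sigma f(t+j)$. The map $A^{100T}$ on $G_2$ commutes with all the $L_i$ near integer times. By Lemma 2.1 and Section 4.2, condition (4.1) therefore follows from
$$f(t)=e^{i\phi}\widehat Rf(t+T), \tag{4.5}$$
for a certain real $\phi=\phi(T)$.

With spectral parameter $1+he$, equation (4.3) becomes
$$\Big(2D_t+\sum_{i\ge1}h^{i/2}\widetilde L_i-e\Big)f=0,\qquad\widetilde L_i=(\mathcal M_t\widehat\Sigma)^{-1}L_i\,\mathcal M_t\widehat\Sigma. \tag{4.6}$$
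The coefficients are smooth across integer times, since the gluing is only a change of coordinates on $X$. By the same commutation, they extend smoothly to $\mathbb R$ through $\widetilde L_i(t+T)=\widehat R^{-1}\widetilde L_i(t)\widehat R$. So the operators $\widetilde L_i$ preserve (4.5).

### 4.4. Solving the transport equations

Let $M=\lceil h^{-c}\rceil$, with $c>0$ small. For functions of $t$ with values in $L^2$, put
$$\|f\|_\ell=\sum_{i\le\ell}\frac{M^{-2i}}{i!}\sup_t\|\partial_t^if\|,\qquad \ell\le2M+2.$$
These norms are submultiplicative, and are uniformly bounded on each fixed Gevrey function.

Under the conjugation in (4.6), the components of $\widehat w$ become linear forms with Gevrey coefficients of size $O(\Omega^2)$. Indeed $\|\Sigma\|=\Omega$, and the flow of $w$ grows by $O(\Omega^{1/n})$. The same bound holds for $\widehat q_2$, which occurs only in period $0$. *The rapid growth of $G_2$ in later periods never enters the equation.* The operator $D_t$ becomes $D_t$ plus a quadratic expression in these linear forms.

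Each position or momentum operator has norm $O(M^{1/2})$ on Hermite functions of degree $O(M)$. The Taylor coefficients of $U$ of order $i\le M$ have norms at most $(CM)^{i+1}$. Consequently, for $f$ of Hermite degree at most $3M$,
$$\|\widetilde L_if\|_{\ell-2}\le(M^C\Omega^6)^i\|f\|_\ell,\qquad1\le i\le M. \tag{4.7}$$

Start with $f_0=e^{ie_0t/2}\mathbf g$, where $e_0=O(1/T)$ is real and chosen so that (4.5) holds. For $1\le j\le M$, solve
$$(2D_t-e_0)f_j=e_jf_0+\sum_{0<i<j}e_if_{j-i}-\sum_{i=1}^j\widetilde L_if_{j-i}$$
subject to (4.5). On Hermite components of positive degree, integration in $t$ and (4.4) give a unique solution, with a loss of at most $CMT$ in norm. On the component along $\mathbf g$ there is one solvability condition, which determines $e_j\in\mathbb C$. We take that component of $f_j(0)$ to be zero.

Put $\Xi=M^{C'}T\Omega^6$, with $C'$ large and independent of $c$. Induction using (4.7) shows that $f_j$ has degree at most $3j$ and that
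$$|e_j|+\|f_j\|_{2(M-j)+2}\le\Xi^{2j-1}.$$
Indeed, each of the at most $2M$ terms in the two sums is bounded by $M^C\Omega^6\,\Xi^{2j-2}$.

Since $\Omega^{12}\asymp h^{-6/25}$, we can fix $c$ so that $h^{1/2}\Xi^2\le h^{1/5}$ for large $T$. Set
$$f=\sum_{j\le M}h^{j/2}f_j,\qquad e=\sum_{j\le M}h^{j/2}e_j.$$
Then $\|f(t)\|=1+o(1)$ and $e=O(1)$. Equation (4.6), truncated at $i=M$, holds with an error of norm $O(M^2h^{M/5})$ and of Hermite degree $O(M)$.

### 4.5. Errors

In period $0$, let $\mathbf d$ be the distance from $(q,r)$ to the centre of the beam. In the other periods, let $\mathbf d$ be the corresponding distance in the variables $(q_3,r)$ only. Since $q=G+\zeta$, the width bounds above show that each power of $\mathbf d$ costs at most $CM^{1/2}h^{1/2}\Omega^2\le h^{1/3}$, after decreasing $c$ if necessary.

All other widths, and the centre itself, are bounded by fixed powers of $1/h$. Hence, for each fixed monomial $Z$ in $q,\widehat w,hD_t$,
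$$\|\mathbf d^{\,\ell}Zu_j\|\le h^{\ell/3-C},\qquad\ell\le2M, \tag{4.8}$$
with $C$ independent of $\ell$ and $M$.

Lift $\mathcal P\chi_0$ to $\mathbb R^{6+m}$ and subtract the truncated model. The difference is an operator of order at most two in $hD_t$ and $\widehat w$, with coefficients bounded by $(CM)^M\mathbf d^{M-1}$. For small $\mathbf d$ this is the Taylor remainder of $U$. For $\mathbf d$ bounded below, it follows from the polynomial growth of the coefficients.

The operator $\mathcal P$ commutes with periodization. Combining (4.8), Section 4.4 and (2.1), we find that the function (4.2) satisfies
$$\|(\mathcal P-1-he)u\|\le h^{M/5-C}.$$

On a small ball about $q^\sharp$, only one translate of $u_0$ contributes to (4.2), up to $O(h^\infty)$. That translate carries all but $O(h^\infty)$ of the mass of $u_0$. So $\|u\|$ is bounded below.

Since $\mathcal P$ is self-adjoint, replacing $e$ by $\operatorname{Re}e$ does not increase the error. Put $z_h=1+h\operatorname{Re}e$, undo the conjugation by the density, and normalize. For large $T$ the error is at most $e^{-M}\le\exp(-h^{-c})$. Together with Lemma 3.2, this proves Theorem 1.1. ∎

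## 5. From quasimodes to the damped wave equation and energy decay

We now prove Theorem 1.2. In this section $t$ denotes time, except in the construction of the escape function.

### 5.1. The metric $g$

The upper bound is (1.1). For the lower bound, put $\omega=\sqrt{z_h}/h$ and $\epsilon_h=h^{-2}\exp(-h^{-c})$. Since $au_h=0$, the function $e^{i\omega t}u_h$ solves the damped wave equation with an error of norm at most $\epsilon_h$. Its energy is at least $\omega^2/2$.

Let $u_h'$ be the spectral projection of $u_h$ onto $\{\Delta_g\le4\omega^2\}$. Then $\|u_h-u_h'\|_{H^2}\le C\epsilon_h$. The data $(u_h',i\omega u_h')$ have norm $O(\omega^{1+s})$ in $H^{1+s}\times H^s$. By Duhamel's formula, the solution with these data differs from $e^{i\omega t}u_h$ by $O((1+t)\omega\epsilon_h)$ in the energy seminorm. Hence
$$f_s(t)\ge c_sh^{2s}\qquad\text{for }0\le t\le\exp(h^{-c}/2).$$
Given a large $t$, choose the first $k_j=1/h$ for which this range contains $t$. Since $k_{j+1}\le Ck_j$, we have $1/h\le C(\log t)^{1/c}$. This gives $f_s(t)\ge c_s(\log t)^{-2s/c}$.

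### 5.2. The metric $g_0$

Parts 1 and 2 of Theorem 1.1 hold for $g_0$ by Lemma 3.2. For $\lambda=0$, the variable $w$ satisfies a closed equation near $\Lambda$, periodic in the coordinate $t$, with $H$ and $p$ as parameters. Its hyperbolic periodic solution $w=0$ at $H=p=1$ continues to a smooth family $w_*(t;H,p)$.

Choose periodic quadratic forms $B_t$ that increase strictly along the linearized flow, and put $\mathcal G=B_t(w-w_*)$. Near $\Lambda$,
$$\{H,\mathcal G\}\ge c|w-w_*|^2\ge c(\phi_1^2+\phi_2^2),$$
where $\phi_1,\phi_2$ are the components of $w-w_*$ in the plane $(r_1,\rho_1)$. On $\Lambda$ we have $\{\phi_1,\phi_2\}=\pm1$, and we order them so that the sign is positive. Make the same construction near $-\Lambda$, and cut off all these functions. By (3.5), we may assume that $\delta$ was chosen so small that these inequalities hold near $\mathcal N$.

Put $\mathcal A=h^2\Delta_{g_0}-1$. Let $Z$ be a compactly microlocalized operator, with wavefront set disjoint from $\mathcal N$, which is elliptic on $S^*X$ outside a small neighbourhood of $\mathcal N$. We use Weyl quantization on half-densities. Apply the sharp Gårding inequality to $[\widehat\phi_1,\widehat\phi_2]$ and the Fefferman–Phong inequality to $[\mathcal A,\widehat{\mathcal G}]$ (see [Zw2]). This gives
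$$h\|u\|^2\le C\big(\|\widehat\phi_1u\|^2+\|\widehat\phi_2u\|^2+\|Zu\|^2+\|\mathcal Au\|^2\big),$$
$$\|\widehat\phi_1u\|^2+\|\widehat\phi_2u\|^2\le C\big(h^{-1}\|\mathcal Au\|\|u\|+\|Zu\|^2+\|\mathcal Au\|^2+h^2\|u\|^2\big).$$
Propagation of singularities from $\{a>0\}$ gives
$$\|Zu\|\le C\big(h^{-1}\|\mathcal Au\|+\|a^{1/2}u\|+h\|u\|\big).$$
Together these imply
$$\|u\|\le Ch^{-2}\|\mathcal Au\|+Ch^{-1/2}\|a^{1/2}u\|.$$

Now let $F=(\mathcal A+iha)u$. Then $h\|a^{1/2}u\|^2\le\|F\|\|u\|$ and $\|\mathcal Au\|\le\|F\|+Ch\|a^{1/2}u\|$. It follows that $\|u\|\le Ch^{-3}\|F\|$. Equivalently,
$$\|(\Delta_{g_0}+i\omega a-\omega^2)^{-1}\|\le C|\omega|$$
for large real $|\omega|$. By the Borichev–Tomilov theorem, in the form given in [AL, Proposition 2.4], this bound is equivalent to $f_1(t)\le C/t$. ∎

## References

[AL] N. Anantharaman and M. Léautaud, Sharp polynomial decay rates for the damped wave equation on the torus, *Anal. PDE* 7 (2014).

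[Bo] J. Bochi, Genericity of zero Lyapunov exponents, *Ergodic Theory Dynam. Systems* 22 (2002).

[BT] A. Bolsinov and I. Taimanov, Integrable geodesic flows with positive topological entropy, *Invent. Math.* 140 (2000).

[BDB] F. Bonechi and S. De Bièvre, Exponential mixing and $|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus, *Comm. Math. Phys.* 211 (2000).

[BD] J. Bourgain and S. Dyatlov, Spectral gaps without the pressure condition, *Ann. of Math.* 187 (2018).

[Bu] N. Burq, Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel, *Acta Math.* 180 (1998).

[BP] L. Butler and G. Paternain, Magnetic flows on Sol-manifolds: dynamical and symplectic aspects, *Comm. Math. Phys.* 284 (2008).

[CSVW] H. Christianson, E. Schenck, A. Vasy and J. Wunsch, From resolvent estimates to damped waves, *J. Anal. Math.* 122 (2014).

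[Co] A. Cohen, Fractal uncertainty in higher dimensions, *Ann. of Math.* 202 (2025).

[DJN] S. Dyatlov, L. Jin and S. Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature, *J. Amer. Math. Soc.* 35 (2022).

[FND] F. Faure, S. Nonnenmacher and S. De Bièvre, Scarred eigenstates for quantum cat maps of minimal periods, *Comm. Math. Phys.* 239 (2003).

[Fr] J. Franks, Necessary conditions for stability of diffeomorphisms, *Trans. Amer. Math. Soc.* 158 (1971).

[HB] J. Hannay and M. Berry, Quantization of linear maps on a torus: Fresnel diffraction by a periodic grating, *Physica D* 1 (1980).

[KH] A. Katok and B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge University Press, 1995.

[Ke] D. Kelmer, Arithmetic quantum unique ergodicity for symplectic linear maps of the multidimensional torus, *Ann. of Math.* 171 (2010).

[Le] G. Lebeau, Équation des ondes amorties, in *Algebraic and Geometric Methods in Mathematical Physics*, Kluwer, 1996.

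[Ma] R. Mañé, On the minimizing measures of Lagrangian dynamical systems, *Nonlinearity* 5 (1992).

[NZ1] S. Nonnenmacher and M. Zworski, Quantum decay rates in chaotic scattering, *Acta Math.* 203 (2009).

[NZ2] S. Nonnenmacher and M. Zworski, Decay of correlations for normally hyperbolic trapping, *Invent. Math.* 200 (2015).

[Ra] J. Ralston, On the construction of quasimodes associated with stable periodic orbits, *Comm. Math. Phys.* 51 (1976).

[RT] J. Rauch and M. Taylor, Decay of solutions to nondissipative hyperbolic systems on compact manifolds, *Comm. Pure Appl. Math.* 28 (1975).

[Ri] G. Rivière, Eigenmodes of the damped wave equation and small hyperbolic subsets, with an appendix by S. Nonnenmacher and G. Rivière, *Ann. Inst. Fourier* 64 (2014).

[Sc] E. Schenck, Exponential stabilization without geometric control, *Math. Res. Lett.* 18 (2011).

[Va] L. Vacossin, Spectral gap for obstacle scattering in dimension 2, *Anal. PDE* 17 (2024).

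[WZ] J. Wunsch and M. Zworski, Resolvent estimates for normally hyperbolic trapped sets, *Ann. Henri Poincaré* 12 (2011).

[Zw1] M. Zworski, Mathematical study of scattering resonances, *Bull. Math. Sci.* 7 (2017).

[Zw2] M. Zworski, *Semiclassical Analysis*, American Mathematical Society, 2012.
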